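\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Stability of Schwarzschild for Einstein--Boltzmann]{Nonlinear Stability of Schwarzschild and Sharp Decay for the Spherically Symmetric Massless Einstein--Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}

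\begin{abstract}
We study the spherically symmetric Einstein--Boltzmann system for massless particles with a bounded cross section, which includes hard balls. We prove that the Schwarzschild black hole is nonlinearly asymptotically stable. Only a weighted supremum norm of the initial distribution has to be small. Near the black hole the number density decays like $t^{-8}$ and the energy density like $t^{-10}$, and the mass of the horizon converges like $t^{-9}$. For hard balls we prove matching lower bounds. The proof combines pointwise bilinear estimates for the gain term with flux, red-shift and trapping estimates along light rays. This appears to be the first nonlinear stability theorem for a black hole coupled to a collisional kinetic gas.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Einstein--Boltzmann system describes a self-gravitating gas whose particles fall freely between binary collisions. Its local Cauchy theory dates from \cite{BCB}, see also \cite{LR} and the survey \cite{And11}. A basic global question is whether a black hole surrounded by a small amount of such a gas settles down again. Black hole stability is known in vacuum \cite{DHRT,KS}, and in spherical symmetry for scalar fields, Dirac fields and collisionless massless particles \cite{DR05,Tre,VR}. With collisions the question has, as far as we know, remained open, even in spherical symmetry. We answer it here for a spherically symmetric massless gas.

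We write the metric as
\begin{equation}\label{metric}
g=-N^{2}dt^{2}+\Gamma^{-2}(dr+NU\,dt)^{2}+r^{2}g_{\mathbb S^{2}},\qquad U=\frac mr,\quad \Gamma=1-\frac mr,
\end{equation}
where $m(t,r)$ is the Hawking mass. The vectors $e_{0}=N^{-1}\pa_{t}-U\pa_{r}$ and $e_{1}=\Gamma\pa_{r}$ are orthonormal, and the gauge condition is $(e_{0}-e_{1})r=-1$. The Schwarzschild metric of mass $M$ is $m=M$, $N=1-M/r$, in the horizon-penetrating slicing of \cite{DB}. We normalize the ADM mass to be $1$ and work in $r\geq\frac32$, so that the inner boundary lies inside the black hole and needs no boundary condition.

A future null momentum is written $p=E(e_{0}+we_{1})+p_{\perp}$, with $E>0$, $|w|\le1$ and $p_\perp$ tangent to the spheres. The distribution function is $f(t,r,E,w)\geq0$. With $dp=2\pi E^{2}dE\,dw$, its moments are
\[
(n,J)=\int(1,w)f\,dp,\qquad (\rho,j,P)=\int(1,w,w^{2})Ef\,dp .
\]
As we check in Appendix \ref{app}, the Einstein--Boltzmann system reduces to
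\begin{equation}\label{EB}
\left\{
\begin{aligned}
&\X f=Q^{+}(f,f)-Q^{-}(f,f),&& f|_{t=0}=f_{0},\\
&e_{1}m=4\pi r^{2}(\Gamma\rho-Uj),&& m|_{r=\infty}=1,\\
&e_{1}\log N=a_{0},&& N|_{r=\infty}=1.
\end{aligned}
\right.
\end{equation}
Here $a_{0}=m/r^{2}+4\pi r(P+j)$, and
\begin{gather}
\X=e_{0}+we_{1}+\alpha E\pa_{E}+\beta(1-w^{2})\pa_{w},\qquad A=4\pi r\big(P+j-w(\rho+j)\big),\label{X}\\
\alpha=\frac{m}{r^{2}}(1+w)(1-2w)-wA,\qquad \beta=\frac1r-\frac{2m}{r^{2}}(1+w)-A.\notag
\end{gather}
To define the collision terms, put $\lra{p,q}=-g(p,q)$. Two null momenta $p,q$ scatter into
\begin{equation}\label{post}
p'=(1-\la)p+\la q+k,\qquad q'=\la p+(1-\la)q-k ,
\end{equation}
where $\la\in[0,1]$, and $k$ is orthogonal to $p$ and $q$ with $|k|^{2}=2\la(1-\la)\lra{p,q}$. Thus $k$ lies on a circle, parametrized by an angle $\phi$, and $1-2\la$ is the cosine of the scattering angle in the center of momentum frame. The gain and loss terms are
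\begin{align*}
Q^{+}(f_{1},f_{2})(p)&=\int_{\R^{3}}\int_{0}^{1}\int_{0}^{2\pi}\frac{\lra{p,q}}{p^{0}q^{0}}\,\sigma\, f_{1}(p')f_{2}(q')\,d\phi\,d\la\,dq,\\
Q^{-}(f_{1},f_{2})(p)&=f_{1}(p)\int_{\R^{3}}\int_{0}^{1}\int_{0}^{2\pi}\frac{\lra{p,q}}{p^{0}q^{0}}\,\sigma\, f_{2}(q)\,d\phi\,d\la\,dq .
\end{align*}
We assume that the cross section $\sigma=\sigma(z,\la)$, where $z=\lra{p,q}$, satisfies
\begin{equation}\label{sigma}
0\leq\sigma\leq\sigma_{0},\qquad |z\pa_{z}\sigma|\leq\sigma_{0}.
\end{equation}
Hard balls correspond to a positive constant $\sigma$, and $\sigma=0$ gives the Einstein--Vlasov system.

The collisionless case is well understood. Decay of massless Vlasov fields on a fixed black hole was proved in \cite{ABJ,Big,BVR,Wei}. The work closest to ours is the thesis of Velozo Ruiz \cite{VR}. It proves the asymptotic stability of Schwarzschild for the spherically symmetric massless Einstein--Vlasov system, using the hyperbolicity of the geodesic flow at the photon sphere. For massive particles near Schwarzschild see \cite{Eo}. With collisions, stability of the vacuum is classical on flat backgrounds \cite{IS,Gla,Str}, and the massless equation has recently been treated on Minkowski and FLRW spacetimes \cite{LNST,STV}.

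Near a black hole, collisions remove two features of the collisionless problem. Particles no longer keep their angular momentum, so the trapped set is refilled at all times. Also, outgoing radiation scatters back from arbitrarily large radii, with arbitrarily small energies. We show that the black hole is nevertheless stable, and that this backscattering sets the decay rate. We use the norms
\[
\n{f}_{0}=\n{(1+E)^{9}f}_{L^{\infty}},\qquad
\n{f}_{1}=\n{f}_{0}+\n{\pa_{r}f}_{0}+\n{E\pa_{E}f}_{0}+\n{(1-w^{2})\pa_{w}f}_{0},
\]
and write $\lra t=1+t$. Strong solutions are defined in Section \ref{sec:local}.

\begin{theorem}[Main Theorem]\label{thm1}
Assume \eqref{sigma} and let $R\geq10^{3}$. There is $\ve_{0}=\ve_0(R,\sigma_0)>0$ with the following property. If $f_{0}\geq0$ is supported in $r\leq R$ and
\begin{equation}\label{data}
\n{f_{0}}_{1}<\infty,\qquad \ve:=\n{f_{0}}_{0}\leq\ve_{0},
\end{equation}
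then \eqref{EB} has a unique global strong solution. The spacetime has an event horizon and a complete future null infinity, and it converges to a Schwarzschild spacetime of mass $M_{+}=1+O(\ve)$.
\end{theorem}

\begin{remark}
The derivatives of $f_{0}$ may be large. Its support may meet the horizon and the photon sphere, and need not be bounded, or bounded away from zero, in energy. Some smallness is needed in the class \eqref{sigma}, since for $\sigma=0$ there are static massless shells around a black hole \cite{And21}. We do not treat massive particles, unbounded cross sections, or perturbations without symmetry.
\end{remark}

We prove Theorem \ref{thm1} in the following quantitative form. Let
\[
\cC=\{(t,r):t\ge0,\ \tfrac32\le r\leq R+t/10\}.
\]

\begin{theorem}\label{thm2}
Under the hypotheses of Theorem \ref{thm1} the following hold. The constants in $(1)$--$(4)$ depend only on $R$ and $\sigma_{0}$.
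\begin{enumerate}[$(1)$]
\item $($Global existence and uniqueness$)$ There is a unique strong solution on $[0,\infty)$, and
\[
0\leq f\lesssim\ve\big(1+E+r^{2}E(1-w)\big)^{-9}.
\]
\item $($Decay$)$ In $\cC$ we have $n\lesssim\ve\lra t^{-8}$ and $\rho\lesssim\ve\lra t^{-10}$.
\item $($Convergence of the metric$)$ There is $M_{+}=1+O(\ve)$ such that $|m-M_{+}|\lesssim\ve\lra t^{-9}$ for $r\leq R$. For all $r\ge\frac32$,
\[
\frac{|m-M_{+}|}{r}+\Big|\frac{N}{1-M_{+}/r}-1\Big|\lesssim\frac{\ve}{t+r}.
\]
\item $($Causal structure$)$ The event horizon is a null hypersurface $r=r_{H}(t)$ with $|r_{H}(t)-2M_{+}|\lesssim\ve\lra t^{-9}$. Future null infinity is complete in the sense of \cite{Chr}, and the final Bondi mass equals $M_{+}$.
\item $($Sharpness$)$ Let $\sigma$ be a positive constant. Suppose that $f_{0}$ has a positive lower bound near a point $(r,E,w)=(r_{1},E_{1},1)$ with $r_{1}\geq3$. Then for large $t$ and $\frac32\le r\leq R$,
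\[
n\approx t^{-8},\qquad \rho\approx t^{-10},\qquad M_{+}-m(t,r_{H}(t))\approx t^{-9},
\]
with constants that also depend on $f_{0}$ and $\sigma$.
\end{enumerate}
\end{theorem}

Part (5) is an analogue of Price's law for a self-gravitating gas. The exponents arise as follows. At radius $r\approx t$ the outgoing particles travel within an angle $t^{-1}$ of each other. Their collisions send back particles of energy $t^{-2}$ with phase space density $t^{-2}$. These particles carry number density $t^{-2}(t^{-2})^{3}$ and energy density $t^{-2}(t^{-2})^{4}$.

\subsection{Outline of Proof}
The argument has three steps.
\begin{enumerate}[\textbf{Step} 1.]
\item Bound the gain term pointwise by moments of $f$, with no loss of momentum weight.
\item Show that the solution continues as long as $\n{f}_{0}$ is bounded and $m$ stays close to $1$.
\item Integrate the gain term along the light rays of the unknown metric, and close a bootstrap that involves no derivative of $f$.
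\end{enumerate}
In Step 3 the loss term is discarded by positivity. This device goes back to Kaniel and Shinbrot \cite{KaS}. For the Newtonian equation it was combined with bilinear gain estimates, so that only a low norm has to be small, in \cite{CDP,CSZ}.

Section \ref{sec:gain} contains Step 1. Its main tool is an exact change of variables on the null cone, in the spirit of the cancellation lemma of \cite{ADVW}. For other pointwise bounds on relativistic gain terms see \cite{JSY}. Our first bound is uniform over all linear weights. A second one measures the interaction of a thin beam with a background of low energy.

Section \ref{sec:local} contains Step 2. As in the Einstein--Vlasov theory of Rein and Rendall \cite{RR}, a curvature identity makes the estimate for first derivatives linear.

Sections \ref{sec:rays} and \ref{sec:global} contain Step 3. Far from the black hole, the collision frequency and the gravitational force of the gas are controlled along each ray by conserved fluxes. Near the black hole, a ray is red-shifted at a definite rate until it enters a thin tube around the unstable manifold of the photon sphere, and afterwards it is attracted to that manifold. Our weights are kinetic versions of the red-shift, Morawetz and $r^{p}$ multipliers of \cite{DR09,DR10}, which were used for Vlasov fields in \cite{Big}. Section \ref{sec:geometry} derives the geometric conclusions, and Section \ref{sec:sharp} proves the lower bounds.

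\section{Pointwise Bilinear Estimates for the Gain Term}\label{sec:gain}
In this section the spacetime point is fixed, and functions are defined on its future null cone. Put
\[
\nu[F](p)=\int\frac{\lra{p,q}}{p^{0}q^{0}}|F(q)|\,dq\leq2\int|F|\,dq .
\]
A \emph{weight} is a linear function $\psi$ of the momentum that is nonnegative on the cone.

\begin{lemma}\label{lem:change}
For fixed $p$ and $\la\in(0,1)$, and any $F\geq0$,
\begin{equation}\label{change}
\int_{\R^3}\int_0^{2\pi}\frac{\lra{p,q}}{p^{0}q^{0}}F(p')\,d\phi\,dq=\frac{2\pi}{\la^{3}}\,\nu[F](p).
\end{equation}
The same holds with $p'$ and $\la$ replaced by $q'$ and $1-\la$. Moreover, every weight satisfies
\begin{equation}\label{weight}
\psi(p)\leq2\psi(p')+2\la\psi(q').
\end{equation}
\end{lemma}
\begin{proof}
Choose a null vector $\underline p$ with $\lra{p,\underline p}=1$, and identify the orthogonal complement of $p,\underline p$ with $\R^{2}$. Write
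\[
q=z\big(\underline p+\xi+\tfrac12|\xi|^{2}p\big),\qquad z=\lra{p,q}>0,\quad\xi\in\R^{2},\qquad \frac{dq}{q^{0}}=z\,dz\,d\xi .
\]
Then $k=\sqrt{2\la(1-\la)z}\,(e_{\phi}+(e_{\phi}\cdot\xi)p)$, with $e_{\phi}$ a unit vector of $\R^{2}$. The coordinates of $p'$ are therefore
\[
z'=\la z,\qquad \xi'=\xi+\sqrt{2(1-\la)/(\la z)}\;e_{\phi}.
\]
For fixed $\phi$ we get $z^{2}dz\,d\xi=\la^{-3}z'^{2}dz'd\xi'$, which is \eqref{change}. The substitution $(\la,k)\mapsto(1-\la,-k)$ exchanges $p'$ and $q'$, and gives the statement for $q'$.

Since $\lra{p,p'}=\la z$, $\lra{p,q'}=(1-\la)z$ and $\lra{p',q'}=z$, we can write $p=(1-\la)p'+\la q'+k'$ with $k'$ orthogonal to $p'$ and $q'$. The vector $(1-\la)p'+\la q'-k'$ is also future null. Hence $\psi(k')\leq(1-\la)\psi(p')+\la\psi(q')$, and \eqref{weight} follows.
\end{proof}

\begin{lemma}[Weighted bilinear estimate]\label{lem:gain}
Let $\psi$ be a weight and $|f|_{\psi}=\sup(1+\psi)^{9}|f|$. Then
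\begin{equation}\label{gain}
(1+\psi)^{9}|Q^{+}(f_{1},f_{2})|\leq C\sigma_{0}\big(|f_{1}|_{\psi}\,\nu[f_{2}]+|f_{2}|_{\psi}\,\nu[f_{1}]\big),
\end{equation}
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
By the symmetry just used, it is enough to treat $\la\leq\frac12$. By \eqref{weight},
\[
(1+\psi(p))^{9}|f_{1}(p')f_{2}(q')|\lesssim|f_{1}|_{\psi}|f_{2}(q')|+\la^{9}|f_{2}|_{\psi}|f_{1}(p')|.
\]
Apply Lemma \ref{lem:change} to each term. The resulting factors $(1-\la)^{-3}$ and $\la^{6}$ are bounded.
\end{proof}

\begin{lemma}[Beam and background]\label{lem:beam}
Let $0<\theta\leq\frac12$ and $0\leq F\leq F_{1}+F_{2}$, where $F_1,F_2\ge0$ and
\[
F_{1}\leq1,\quad\int(1+E^{-1})F_{1}\,dp\leq\theta^{5},\qquad
F_{2}\leq\min\Big(\theta,\frac{\theta^{2}}{E}\Big),\quad\int F_{2}\,dp\leq\theta^{4}.
\]
Then $Q^{+}(F,F)\leq C\sigma_{0}\theta^{5}$.
\end{lemma}
\begin{proof}
Again let $\la\leq\frac12$. We have
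\[
F(p')F(q')\leq\theta F(q')+F_{1}(q')+F_{1}(p')F_{2}(q').
\]
By Lemma \ref{lem:change} for $q'$, the first two terms contribute $O(\theta^{5})$. So does the part $\la\leq\theta$ of the third term, where we use $F_{1}\leq1$. For $\theta\leq\la\leq\frac12$, note that
\[
2p^{0}q'^{0}\geq\lra{p,q'}\geq\frac{\lra{p,p'}}{2\la},\qquad\text{so}\qquad F_{2}(q')\leq\frac{4\la\theta^{2}p^{0}}{\lra{p,p'}}.
\]
Apply \eqref{change} to the function $q\mapsto p^{0}F_{1}(q)/\lra{p,q}$. This part contributes at most
\[
C\theta^{2}\int_{\theta}^{1/2}\la^{-2}d\la\int E^{-1}F_{1}\,dp\lesssim\theta^{6}.\qedhere
\]
\end{proof}

\section{Strong Solution and the Continuation Criterion}\label{sec:local}
A \emph{strong solution} is a solution of \eqref{EB} with $f\geq0$ and $|m-1|\leq\frac15$, such that $\n{f(t)}_{1}$, $\n{\pa_{t}f(t)}_{0}$ and the $r$-support of $f(t)$ are locally bounded in $t$. Note that
\begin{equation}\label{NX}
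N\X=\pa_{t}+N(v\,\pa_{r}+\alpha S+\beta W),\qquad v=w-U(1+w),
\end{equation}
where $S=E\pa_{E}$ and $W=(1-w^{2})\pa_{w}$. We call the integral curves $(r,E,w)(s)$ of \eqref{NX} \emph{rays}, and a dot denotes $d/ds$. The motion of $(r,w)$ does not depend on $E$, and the equation for $E$ is linear. The angular momentum $L=rE\sqrt{1-w^{2}}$ is constant on rays.

At $r=\frac32$ we have $v\leq1-2m/r<0$, so every ray can be followed back to time $0$. For $|w|<1$ the functions $f$ and $Q^{\pm}$ are locally Lipschitz, so Duhamel's formula holds on every such ray.

\begin{proposition}\label{prop:local}
Let $f_{0}\geq0$ be supported in $r\leq R$, with $\n{f_{0}}_{1}<\infty$ and $|m(0,\cdot)-1|\leq\frac1{10}$.
\begin{enumerate}[$(1)$]
\item There is a unique strong solution on a time interval whose length depends only on $\n{f_{0}}_{1}$, $R$ and $\sigma_{0}$. It is supported in $r\leq R+t$.
\item A strong solution on $[0,T)$, $T<\infty$, extends beyond $T$ if $|m-1|\leq\frac1{10}$ and $\sup_{t<T}\n{f(t)}_{0}<\infty$.
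\end{enumerate}
\end{proposition}
\begin{proof}
The field $B=wS+W$ generates the boosts in the direction $e_{1}$. Since $EQ^{\pm}$ is Lorentz equivariant,
\[
BQ^{\pm}(f_{1},f_{2})=Q^{\pm}(Bf_{1},f_{2})+Q^{\pm}(f_{1},Bf_{2})-wQ^{\pm}(f_{1},f_{2}).
\]
Dilating $p$ and $q$ gives the same formula for $S$, except that the last term becomes the collision term with cross section $3\sigma+2z\pa_{z}\sigma$. We use \eqref{gain} with $\psi=E$, and $|Q^{-}(f_1,f_2)|\lesssim|f_{1}|\nu[f_{2}]$. This yields
\begin{equation}\label{tame}
\n{Q^{\pm}(f_{1},f_{2})}_{i}\lesssim\n{f_{1}}_{0}\n{f_{2}}_{i}+\n{f_{1}}_{i}\n{f_{2}}_{0},\qquad i=0,1.
\end{equation}

(1) Start from $f^{(0)}=f_{0}$. Given $f^{(k)}$, define $m^{(k)}$, $N^{(k)}$ and $\X^{(k)}$ by the last two lines of \eqref{EB} and by \eqref{X}. Then solve the linear problem
\[
\X^{(k)}f^{(k+1)}+Q^{-}(f^{(k+1)},f^{(k)})=Q^{+}(f^{(k)},f^{(k)}),\qquad f^{(k+1)}(0)=f_{0}.
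\]
The iterates are nonnegative. They are supported in $r\leq R+t$, because $|Nv|\leq1$ in the vacuum region outside.

Suppose that $\n{f^{(k)}}_{1}\leq K:=2\n{f_{0}}_{1}$ and $|m^{(k)}-1|\leq\frac15$. The fields $\pa_{r},S,W$ commute. The coefficients in \eqref{NX}, and their derivatives along these fields, are bounded in terms of $K$ and $R$. By \eqref{tame} and Gronwall's inequality, $\n{f^{(k+1)}}_{1}\leq K$ and $\n{\pa_{t}f^{(k+1)}}_{0}\leq C_K$ for a time independent of $k$. Thus $\n{f^{(k+1)}(t)-f_{0}}_{0}\leq C_Kt$. Continuous dependence for the mass equation then gives $|m^{(k+1)}-1|\leq\frac15$ for a time independent of $k$.

The coefficients depend on $f^{(k)}$ in a Lipschitz way from $\n{\cdot}_{0}$ to $L^{\infty}$. Hence
\[
\n{(f^{(k+1)}-f^{(k)})(t)}_{0}\leq C_K\int_{0}^{t}\n{(f^{(k)}-f^{(k-1)})(s)}_{0}\,ds .
\]
The iterates therefore converge to a strong solution. The same estimate gives uniqueness.

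(2) Under the hypotheses, $N^{\pm1}$, $\Gamma^{\pm1}$, $e_{1}U$ and the moments of $f$ are bounded. Put $a_{1}=m/r^{2}-4\pi r(\rho+j)$. Then
\begin{equation}\label{Xgeom}
\X=e_{0}+we_{1}-(a_{0}+wa_{1})B+r^{-1}\big((1-w^{2})US+(\Gamma-wU)W\big).
\end{equation}
Let $D=e_{1}-a_{1}B$. In $[D,\X]$ the terms that contain derivatives of moments add up to
\[
-(e_{1}a_{0}+we_{1}a_{1})B+(e_{0}a_{1}+we_{1}a_{1})B=(e_{0}a_{1}-e_{1}a_{0})B .
\]
This coefficient is bounded, by the curvature identity \eqref{gauss}. So for $V\in\{D,S,W\}$, the commutator $[V,\X]$ is a combination of $\X,D,S,W$ with bounded coefficients. Together with \eqref{tame}, this gives $\n{\X(Vf)}_{0}\leq C\n{f}_{1}$ in the sense of distributions.

We integrate along almost every ray, using that $\alpha$ is bounded. The norm $\n{f}_{1}$ is equivalent to the one in which $\pa_{r}$ is replaced by $D$. Gronwall's inequality thus bounds $\n{f(t)}_{1}$ on $[0,T)$, and (1) extends the solution.
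\end{proof}

\section{Estimates along Light Rays}\label{sec:rays}
Let
\[
h=1+r^{2}(1-w),\qquad\psi=Eh,\qquad\nu=\nu[f]=n-wJ .
\]
At each point $\psi$ is a weight. In this section and the next we consider a strong solution on $[0,T]$, with data as in Theorem \ref{thm1}, that satisfies the bootstrap assumptions
\begin{gather}
|m-1|\leq\tfrac1{10},\qquad f\leq\eta(1+\psi)^{-9},\label{B1}\\
n\leq\eta\lra t^{-8},\qquad\rho\leq\eta\lra t^{-10}\qquad\text{in }\cC.\label{B2}
\end{gather}
Here $\eta\geq\ve$ is small. Implicit constants, and constants $c>0$, depend only on $R$ and $\sigma_{0}$.

Integrating \eqref{B1} over the momenta gives
\begin{equation}\label{moments}
n+\rho\lesssim\eta r^{-2},\qquad(n-J)+(\rho-j)\lesssim\eta r^{-4}.
\end{equation}
By \eqref{EB} and \eqref{e0m}, with $(E',w')$ as integration variables,
\begin{equation}\label{dm}
(e_{0}+we_{1})m=4\pi r^{2}\!\int(w-w')(\Gamma-Uw')E'f\,dp',\qquad A=4\pi r\!\int(w'-w)(1+w')E'f\,dp'.
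\end{equation}

For $r\geq R$ we have $\pa_{r}m\geq2\pi r^{2}\rho$. Hence
\begin{equation}\label{lapse}
\int_{r}^{\infty}2\pi r'\rho\,dr'\leq\frac{1-m(t,r)}{r},\qquad|\log N|\leq\frac2r\qquad(r\geq R).
\end{equation}
With \eqref{moments}, it follows that $N\approx1$ everywhere. Then \eqref{B2} gives
\begin{equation}\label{interior}
|\pa_{t}m|+|\pa_{r}m|+r|A|\lesssim\eta r^{2}\lra t^{-10}\qquad\text{in }\cC.
\end{equation}
Since $m(0,R)=1$, and $m(t,R)\leq m(t,r)\leq1$ for $r\geq R$, we conclude that
\begin{equation}\label{mass}
|m-1|\lesssim\eta\qquad\text{everywhere}.
\end{equation}

Finally, let $\cN=-\int_{r}^{\infty}r'^{2}n\,\Gamma^{-1}dr'$. Conservation of particles, \eqref{number}, gives $e_{1}\cN=r^{2}n$ and $e_{0}\cN=-r^{2}J$. At $r=\frac32$ we have $U\geq\Gamma$, so $\pa_{t}\cN=Nr^{2}(nU/\Gamma-J)\geq0$ there. Therefore
\begin{equation}\label{Nbound}
|\cN|\lesssim\ve\qquad\text{everywhere}.
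\end{equation}

\subsection{The Far Zone}
A \emph{far segment} is a piece of a ray contained in $r\geq R$. Put $y=rw$ and $b=r\sqrt{1-w^{2}}=L/E$.

\begin{lemma}\label{lem:far}
On a far segment with least radius $r_{\min}$ the following hold.
\begin{enumerate}[$(1)$]
\item $\frac9{10}\leq\dot y\leq\frac{11}{10}$, $\dot w\geq0$, and $\frac{d}{ds}(rv)>0$.
\item $\int(r^{2}\nu+r|A|)\,ds\lesssim\eta$, and the total variation of $\log E$ is $O(1/r_{\min})$.
\item $h\approx1+b^{2}+\min(y,0)^{2}$, and $h(s)\gtrsim h(s')$ for $s\leq s'$.
\end{enumerate}
Moreover, on any ray the times at which $r\leq R$ form an interval.
\end{lemma}
\begin{proof}
We have $r\beta=1-2U(1+w)+O(\eta)>0$ and $\dot y=N\big(wv+(1-w^{2})r\beta\big)$. Since $R\geq10^{3}$, \eqref{lapse} gives the first two claims in (1). The third follows from $rv=y-m(1+w)$, $\dot m=O(\eta)$ and $\dot w\leq2/r$. It shows that $r$ has no local maximum in $r>R$, which proves the last assertion of the lemma.

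Since $r\geq\max(|y|,r_{\min})$, we have $\int r^{-2}ds\lesssim1/r_{\min}$. Next,
\[
Nr^{2}\nu=-\dot\cN+Nr^{2}(1+w)(n-J).
\]
So \eqref{moments} and \eqref{Nbound} bound $\int r^{2}\nu\,ds$. Writing $w-w'=(1-w')-(1-w)$ in \eqref{dm}, we get
\[
2\pi Nr^{2}(1-w)\rho\leq-\dot m+4\pi Nr^{2}(\rho-j),\qquad r|A|\leq8\pi r^{2}\big((1-w)\rho+\rho-j\big).
\]
So \eqref{moments} and \eqref{mass} bound $\int r|A|\,ds$. As $|\alpha|\lesssim r^{-2}+|A|$, this proves (2).

For (3), note that $h-1=r(r-y)$ and $r^{2}=b^{2}+y^{2}$. Thus $h-1\approx b^{2}$ if $y\geq0$, and $h-1\approx r^{2}$ if $y\leq0$. By (2), $b$ is constant up to a bounded factor, and $y$ increases.
\end{proof}

\subsection{The Near Zone}
The unstable and stable manifolds of the photon sphere in the Schwarzschild spacetime of mass $1$ are the graphs of
\[
w_{\pm}(x)=\frac{27(x-1)\pm x^{2}(x-3)\sqrt{x(x+6)}}{27+x^{4}} .
\]

\begin{lemma}\label{lem:near}
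Let $t\leq T$, $\mu=m(t,R)$ and $\zeta=w-w_{+}(r/\mu)$. Suppose that a ray satisfies $r\leq R$ on $[s_{1},s_{2}]\subset[0,t]$. Then there is $s_{*}\in[s_{1},s_{2}]$ such that
\begin{align}
E(s)&\gtrsim e^{c(s_{*}-s)_{+}}E(s_{2})\qquad(s_{1}\leq s\leq s_{2}),\label{redshift}\\
|\zeta(s_{2})|&\lesssim e^{-c(s_{2}-s_{*})}+(1+t-s_{2})\lra{s_{2}}^{-10}.\label{tube}
\end{align}
\end{lemma}
\begin{proof}
Put $x=r/\mu\in[\frac54,2R]$. The variables $(x,\log E,w)$ evolve by the vector field $(N/\mu)(\Y+O(\varpi))$, where
\[
\Y=v_{0}\pa_{x}+\frac{(1+w)(1-2w)}{x^{2}}S+\frac{x-2(1+w)}{x^{2}}W,\qquad v_{0}=w-\frac{1+w}{x},
\]
and $\varpi=|A|+|m-\mu|$. By \eqref{interior},
\begin{equation}\label{varpi}
\varpi(s)\lesssim\eta\min\big(\lra s^{-9},\,(1+t-s)\lra s^{-10}\big).
\end{equation}
Let $\cE=E(1-(1+w)/x)$. Direct computation gives
\begin{equation}\label{identities}
\Y\cE=\Y L=0,\qquad\Y\big((x-3)Ev_{0}\big)=E\Big(v_{0}^{2}+(1-w^{2})\frac{(x-3)^{2}}{x^{2}}\Big).
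\end{equation}

\emph{The tube.} The conserved quantity $27\cE^{2}-L^{2}/\mu^{2}$ factors as
\begin{equation}\label{factor}
27\cE^{2}-L^{2}/\mu^{2}=E^{2}(x^{2}+27x^{-2})(w-w_{+})(w-w_{-}).
\end{equation}
Since $w_{+}\neq w_{-}$ for $x\neq3$, the field $\Y$ is tangent to $\{\zeta=0\}$. Hence $\Y\zeta=-\kappa\zeta$ with $\kappa(x,w)$ smooth. From $w_{+}(3)=\frac12$ and $w_{+}'(3)=(\sqrt3-1)/4$ we find $\kappa(3,\frac12)=\sqrt3/6$. On $\{\zeta=0\}$, with $\varrho=\sqrt{x(x+6)}$,
\[
x(27+x^{4})v_{0}=(x-3)\varrho\,\big[x^{2}(x-1)-(x-3)\varrho\big].
\]
The bracket is positive for $x>1$, because $\varrho<x+3$. So for large $K$ the function $\kappa+2K(x-3)v_{0}$ is positive on $\{\zeta=0\}$. Put $\tilde\zeta=e^{-K(x-3)^{2}}\zeta$. On a sufficiently thin tube $\mathcal T=\{|\tilde\zeta|\leq\delta\}$ we obtain
\[
\frac{d}{ds}|\tilde\zeta|\leq-c|\tilde\zeta|+C\varpi .
\]
For small $\eta$, a ray that enters $\mathcal T$ stays in it until time $s_{2}$. Let $s_{*}$ be the first time in $[s_1,s_2]$ at which the ray is in $\mathcal T$, and let $s_{*}=s_{2}$ if there is none. Integrating the last inequality and using \eqref{varpi} gives \eqref{tube}.

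\emph{The red-shift.} The right side of the last identity in \eqref{identities} vanishes only at two points, $(x,w)=(3,\frac12)$ and $(2,1)$. Near the first it is comparable to $Ed^{2}$, where $d$ is the distance to that point. The function $\Y((x-3)^{2}E)$ is $O(Ed^{2})$ near the first point, and equals $-E/2$ at the second. For small $\delta'>0$, the function
\[
\Psi=2R\,\cE-(x-3)Ev_{0}+\delta'(x-3)^{2}E
\]
therefore satisfies $\Y\Psi\leq0$ everywhere, and $\Y\Psi\leq-cE$ outside $\mathcal T$.

We have $\cE^{2}-E^{2}v_{0}^{2}=E^{2}(1-w^{2})(1-2/x)$. So for $x\geq2$ we get $\Psi\geq\cE+\delta'(x-3)^{2}E>0$. By compactness, $\Psi\approx E$ on $x\geq x_{1}$ for some $x_{1}<2$. In this region
\[
\frac{d}{ds}\log\Psi\leq-c\,\mathbf 1_{\{s<s_{*}\}}+C\varpi,
\]
and $\int\varpi\,ds\lesssim\eta$. In $x\leq x_{1}$ we have $\dot x\leq-c$. The ray thus spends only a bounded final time interval there, during which $E$ changes by a bounded factor. This proves \eqref{redshift}.
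\end{proof}

A ray consists of at most two far segments and one piece in $r\leq R$. On that piece $h\approx1$ and $\nu\leq2\eta\lra s^{-8}$. Lemmas \ref{lem:far} and \ref{lem:near} therefore give, on every ray,
\begin{equation}\label{monotone}
E(s)\gtrsim E(s'),\quad h(s)\gtrsim h(s')\quad(s\leq s'),\qquad\int\nu\,ds\lesssim\eta .
\end{equation}

\section{Global Existence and Decay}\label{sec:global}
We keep the assumptions \eqref{B1}--\eqref{B2} and put $\tilde\ve=\ve+\eta^{2}$. Along a ray, write $f(s)$ for the value of $f$ at time $s$. Since $Q^{-}\geq0$, Lemma \ref{lem:gain} gives
\begin{equation}\label{duhamel}
f(t)\leq f(s_{0})+C\int_{s_{0}}^{t}Q^{+}(f,f)\,ds,\qquad Q^{+}(f,f)\lesssim\eta\,\nu\,(1+\psi)^{-9}.
\end{equation}
Take $s_{0}=0$ and use \eqref{monotone}. As $h\lesssim1$ on the support of $f_{0}$, we obtain
\begin{equation}\label{B1improved}
f\lesssim\tilde\ve\,(1+\psi)^{-9}.
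\end{equation}
To get decay, we follow each ray backward until it leaves $\cC$.

\begin{lemma}\label{lem:decomp}
There is $t_{0}=t_0(R,\sigma_0)$ with the following property. Let $(t,r)\in\cC$ and $t_{0}\leq t\leq T$. For the ray ending at $(t,r,E,w)$, let $s_{0}$ be the least time in $[t/4,t]$ such that the ray lies in $\cC$ on $[s_{0},t]$. Put $\Lambda(s)=\psi(s)/E$. Then $s_{0}$ and $\Lambda$ are independent of $E$, and
\begin{equation}\label{Lambda}
\Lambda(s)\gtrsim h,\qquad\int_{-1}^{1}\int_{s_{0}}^{t}\Lambda(s)^{-3}\,ds\,dw\lesssim1 .
\end{equation}
Moreover, there is a set $\Sigma=\Sigma(t,r)\subset[-1,1]$ with $|\Sigma|\lesssim t^{-10}$ such that
\begin{equation}\label{entry}
f(s_{0})\lesssim\tilde\ve\Big[t^{-2}(1+t^{2}E)^{-9}+(1+t^{6}E)^{-9}+\mathbf 1_{\Sigma}(w)(1+Eh)^{-9}\Big].
\end{equation}
Here $r,E,w,h$ without an argument denote the values at time $t$.
\end{lemma}
\begin{proof}
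The first bound in \eqref{Lambda} follows from \eqref{monotone}. Let $\mu$ and $\zeta$ be as in Lemma \ref{lem:near}.

\emph{The set $\Sigma$.} Suppose that the ray meets $r\leq R$ during $[s_{0},t]$, and let $[s_{1},s_{2}]$ be the set of these times. Take $s_{*}$ from Lemma \ref{lem:near} and put $\tau=s_{2}-s_{*}$. We claim that
\begin{equation}\label{zeta}
|\zeta(t)|\lesssim e^{-c\tau}+t^{-10}.
\end{equation}
If $s_{2}=t$, this is \eqref{tube}. Otherwise $[s_{2},t]$ is a far segment. By Lemma \ref{lem:far}, $r(s)$ increases on it, $w(s)\geq0$, and $t-s_{2}\lesssim r$. The function $\cE=E(1-\mu(1+w)/r)$ would be constant on rays if $m=\mu$ and $A=0$. Hence, by \eqref{interior},
\[
\Big|\frac{d}{ds}\log\cE\Big|\lesssim|A|+\frac{|m-\mu|}{r(s)^{2}}\lesssim r\,t^{-10}\qquad\text{on }[s_{2},t].
\]
So $27-L^{2}/(\mu\cE)^{2}$, which is bounded at time $s_{2}$, changes by $O(r^{2}t^{-10})$. By \eqref{factor}, its absolute value is comparable to $r(s)^{2}|\zeta(s)|$, because $w_{-}\leq-\frac12$ on this segment. Thus $r^{2}|\zeta(t)|\lesssim|\zeta(s_{2})|+r^{2}t^{-10}$, and \eqref{tube} gives \eqref{zeta}.

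Let $\Sigma=\{w:|w-w_{+}(r/\mu)|\leq C_{1}t^{-10}\}$ with $C_{1}$ large. By \eqref{zeta},
\begin{equation}\label{tau}
\tau\lesssim1+\big|\log|w-w_{+}(r/\mu)|\big|\lesssim\log t\qquad\text{for }w\notin\Sigma .
\end{equation}

\emph{Proof of \eqref{Lambda}.} By \eqref{redshift}, the interval $[s_{1},s_{2}]$ contributes $O(1+\tau)$ to $\int\Lambda^{-3}ds$. The integral of $\tau$ in $w$ is bounded, by \eqref{tau} off $\Sigma$ and by $\tau\leq t$ on $\Sigma$.

On far segments $\Lambda(s)\gtrsim h(s)$, and we use Lemma \ref{lem:far}. The times with $y\leq0$ contribute $O(\int(1+y^{2})^{-3}dy)=O(1)$. The times with $y\geq0$ form an interval of length $O(1)$ on a segment ending at $s_{1}$, and of length $O(r)$ on a segment ending at $t$. They contribute $O(1+rh^{-3})$. Since $\int rh^{-3}dw\lesssim1$, this proves \eqref{Lambda}.

\emph{Proof of \eqref{entry} when $s_{0}>t/4$.} In this case $r(s_{0})=R+s_{0}/10$ and $\dot r(s_{0})\leq\frac1{10}$. Hence $w(s_{0})\leq\frac12$ and $h(s_{0})\gtrsim t^{2}$. By \eqref{monotone}, for all $s\leq s_{0}$ we have $\psi(s)\gtrsim t^{2}E$ and $r(s)\gtrsim t$. For large $t_{0}$, the interval $[0,s_{0}]$ is therefore a far segment with $f(0)=0$. By Lemma \ref{lem:far}, $\int_{0}^{s_{0}}\nu\,ds\lesssim\eta t^{-2}$. Now \eqref{duhamel} on $[0,s_{0}]$ gives the first term of \eqref{entry}.

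\emph{Proof of \eqref{entry} when $s_{0}=t/4$.} If $w\in\Sigma$, then \eqref{B1improved} and \eqref{monotone} give the third term. Let $w\notin\Sigma$. On $[t/4,t]$ we have $|y|\leq R+t/10$, while $\dot y\geq\frac9{10}$ on far segments. So for large $t$ the ray meets $r\leq R$, and each of $[t/4,s_{1}]$ and $[s_{2},t]$ has length at most $t/8$. Thus $s_{2}-s_{1}\geq t/2$, and \eqref{tau} gives $s_{*}-s_{1}\geq t/4$. By \eqref{redshift} and \eqref{monotone}, $E(s_{0})\gtrsim e^{ct/4}E$. Then \eqref{B1improved} gives the second term.
\end{proof}

\begin{proposition}\label{prop:decay}
For $(t,r)\in\cC$ with $t\le T$, we have $n\lesssim\tilde\ve\lra t^{-8}$ and $\rho\lesssim\tilde\ve\lra t^{-10}$.
\end{proposition}
\begin{proof}
For $t\leq4t_{0}$ this follows from \eqref{B1improved}. Let $t\geq t_{0}$. On $[s_{0},t]$ we have $\nu\lesssim\eta t^{-8}$, and $h\lesssim t^{2}$ in $\cC$. By \eqref{duhamel} and Lemma \ref{lem:decomp}, the function $F=(1+\psi)^{5}f$ satisfies $F\lesssim\tilde\ve(F_{1}+F_{2})$, where
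\begin{align*}
F_{1}&=\mathbf 1_{\Sigma}(w)(1+E)^{-4}+(1+t^{6}E)^{-4},\\
F_{2}&=t^{-2}(1+t^{2}E)^{-4}+t^{-8}\int_{s_{0}}^{t}(1+E\Lambda(s))^{-4}\,ds .
\end{align*}
From $|\Sigma|\lesssim t^{-10}$ and \eqref{Lambda} we get
\[
F_{1}\lesssim1,\quad\int(1+E^{-1})F_{1}\,dp\lesssim t^{-10},\qquad F_{2}\lesssim\min\Big(t^{-2},\frac{t^{-4}}{E}\Big),\quad\int F_{2}\,dp\lesssim t^{-8}.
\]
In particular $n\lesssim\tilde\ve t^{-8}$.

Up to constants, these are the hypotheses of Lemma \ref{lem:beam} with $\theta=t^{-2}$. Since $\psi(p)\leq\psi(p')+\psi(q')$, we obtain the improved bound
\[
Q^{+}(f,f)\leq(1+\psi)^{-5}Q^{+}(F,F)\lesssim\tilde\ve^{2}\,t^{-10}(1+\psi)^{-5}\qquad\text{in }\cC\cap\{t\geq t_{0}\}.
\]
For $t\geq4t_{0}$ we insert it in the first inequality of \eqref{duhamel}:
\[
f\lesssim f(s_{0})+\tilde\ve^{2}t^{-10}\int_{s_{0}}^{t}(1+E\Lambda(s))^{-5}\,ds .
\]
Multiply by $E$ and integrate over the momenta. By \eqref{entry} and \eqref{Lambda}, $\rho\lesssim\tilde\ve t^{-10}$.
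\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2} (1) and (2)}]
Take $\eta=C_{*}\ve$ with $C_{*}$ large, and then take $\ve_{0}$ small. The assumptions \eqref{B1}--\eqref{B2} hold at $t=0$ with their constants halved. By \eqref{mass}, \eqref{B1improved} and Proposition \ref{prop:decay}, they hold with their constants halved on every interval $[0,T]$ on which they hold. The quantities involved are continuous in time for a strong solution. So \eqref{B1}--\eqref{B2} hold on the whole interval of existence, and Proposition \ref{prop:local} shows that this interval is $[0,\infty)$.
\end{proof}

\section{Convergence to Schwarzschild}\label{sec:geometry}
All estimates of Section \ref{sec:rays} now hold globally with $\eta\approx\ve$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm2} (3)}]
By \eqref{interior}, the limit $M_{+}=\lim_{t\to\infty}m(t,R)$ exists, and
\[
|m-M_{+}|\lesssim\ve\big(\lra t^{-9}+r^{3}\lra t^{-10}\big)\qquad\text{in }\cC.
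\]
Outside $\cC$ we have $r\approx t+r$, and we use \eqref{mass}. For the lapse,
\[
\Big|\log\frac{N}{1-M_{+}/r}\Big|\lesssim\int_{r}^{\infty}\Big(\frac{|m-M_{+}|}{r'^{2}}+r'\rho\Big)dr'.
\]
The part of the integral inside $\cC$, present only if $r\lesssim\lra t$, is $O(\ve\lra t^{-8})$. The rest is $O(\ve/(t+r))$ by \eqref{lapse} and \eqref{mass}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2} (4)}]
Outgoing radial rays solve $\dot r=N(1-2m/r)$. Those that reach $r=3$ escape to infinity. The initial radii in $[\frac32,3]$ whose rays reach $\frac32$, and those whose rays reach $3$, form two disjoint, nonempty, relatively open sets. So some ray $r_{H}$ does neither. It satisfies
\[
|r_{H}(t)-2M_{+}|\leq2\sup_{s\geq t,\ r\leq3}|m(s,r)-M_{+}|\lesssim\ve\lra t^{-9}.
\]
Otherwise it would move away from $2M_{+}$, with speed bounded below, from time $t$ on. Near $r=2M_{+}$ we have $\pa_{r}[N(1-2m/r)]\geq c$, so there is only one such ray. Thus every point with $r>r_{H}$ sends a ray to infinity. Every future causal curve has $\dot r\leq N(1-2m/r)$, so none leaves $r\leq r_{H}$. Hence $r=r_{H}$ is the event horizon.

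Let $\gamma$ be an escaping radial ray, with affine tangent $E_{\gamma}(e_{0}+e_{1})$. The ingoing null vector $E_{\gamma}^{-1}(e_{0}-e_{1})$ is parallel along $\gamma$. Completeness of null infinity means that the geodesics with these initial tangents have affine length tending to infinity with $r_\gamma$. On such a geodesic $r$ decreases at the affine rate $E$. By Lemma \ref{lem:far}, $E_{\gamma}$ and $E$ are bounded above and below in $r\geq R$. So the affine length is at least a constant times $r_{\gamma}-R$, as required.

Finally, consider the outgoing radial ray that crosses $r=R$ at time $u$. By \eqref{dm}, $0\le\dot m\lesssim r^{2}(\rho-j)$ on it. We use \eqref{B2} inside $\cC$, and \eqref{moments} outside $\cC$, where $r\gtrsim u$. It follows that the limit of $m$ along the ray, which is the Bondi mass, equals $m(u,R)+O(\ve/u)$. This tends to $M_{+}$.
\end{proof}

\section{Sharpness of the Decay Rates}\label{sec:sharp}
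We prove Theorem \ref{thm2} (5). Constants may now depend on $f_{0}$ and $\sigma$. Since $Q^{-}(f,f)\lesssim\nu f$ and $\int\nu\,ds\lesssim\ve$, on every ray with $|w|<1$ we have
\begin{equation}\label{lower}
f(t)\gtrsim f(s)+\int_{s}^{t}Q^{+}(f,f)\,ds'\qquad(s\leq t).
\end{equation}
Let $(r_{\gamma},E_{\gamma},1)$ be the ray starting at $(r_{1},E_{1},1)$. It escapes, and $E_{\gamma}$ has a limit $E_{\infty}>0$ by Lemma \ref{lem:far}.

\begin{lemma}[The outgoing shell]\label{lem:shell}
There are $\delta,t_{1}>0$ such that $f\gtrsim1$ whenever
\[
t\geq t_{1},\qquad|r-r_{\gamma}(t)|\leq\delta,\qquad0<r^{2}(1-w)\leq\delta,\qquad|\log(E/E_{\infty})|\leq\delta .
\]
\end{lemma}
\begin{proof}
Choose $\delta_{0}$ so that $f_{0}\gtrsim1$ when $|\log(E/E_{1})|\leq3\delta_{0}$ and $(r,w)$ is near $(r_{1},1)$. Choose $t_{1}$ so that $r_{\gamma}(t_{1})\geq2R$, and so that $\log E$ varies by at most $\delta_{0}/2$ on every far segment in $r\geq r_{\gamma}(t_{1})/2$. By \eqref{lower} and continuity of the flow, $f\gtrsim1$ at time $t_{1}$ on a set
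\begin{equation}\label{good}
|r-r_{\gamma}(t_{1})|+1-w\leq\delta_{1},\qquad|\log(E/E_{\gamma}(t_{1}))|\leq2\delta_{0}.
\end{equation}
Let $c_{+}=N(1-2m/r)$, so that $\dot r=c_{+}-N\Gamma(1-w)$. By \eqref{EB} and \eqref{moments},
\[
\frac{\pa_{r}c_{+}}{N}=O(r^{-2})+4\pi r\Big(P+j-2\rho+\frac U\Gamma(j-P)\Big)=O(r^{-2}),
\]
because $|\rho-P|+|j-P|\lesssim\rho-j$.

Follow a point as in the statement backward to time $t_{1}$. As long as $|r-r_{\gamma}|\leq1$ and $w\geq0$, Lemma \ref{lem:far} gives $r^{2}(1-w)\approx b^{2}\lesssim\delta$. Hence
\[
\Big|\frac{d}{ds}(r-r_{\gamma})\Big|\lesssim r_{\gamma}^{-2}\big(|r-r_{\gamma}|+\delta\big),
\]
and $|r-r_{\gamma}|\lesssim\delta$ by Gronwall's inequality. For small $\delta\le\delta_0$ the two conditions persist down to $t_{1}$, and the ray arrives in the set \eqref{good}. Now apply \eqref{lower}.
\end{proof}

\begin{lemma}[Backscattering]\label{lem:back}
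There are $\ell,\delta_{2}>0$ such that, for large $t$, we have $Q^{+}(f,f)\gtrsim r^{-2}$ whenever
\[
|r-r_{\gamma}(t)|\leq\delta,\qquad w\leq0,\qquad|r^{2}E(1-w)-\ell|\leq\delta_{2}.
\]
\end{lemma}
\begin{proof}
Use the components $p_{\pm}=E(1\pm w)$, for which $|p_{\perp}|^{2}=p_{+}p_{-}$. The map
\[
\Theta_{r}(p_{+},p_{-},p_{\perp})=(p_{+},r^{2}p_{-},rp_{\perp})
\]
is a boost followed by dilation by $r$. By Lemma \ref{lem:shell}, there is an open neighborhood $\Omega$ of $(2E_{\infty},0,0)$ in the cone such that $f\gtrsim\mathbf 1_{\Omega}\circ\Theta_{r}$ for almost all momenta, when $t$ is large and $|r-r_{\gamma}|\leq\delta$. For constant $\sigma$, the operator $EQ^{+}$ is Lorentz equivariant and homogeneous of degree four. Therefore
\[
EQ^{+}(f,f)(p)\gtrsim r^{-4}\,\Phi(\Theta_{r}p),\qquad\Phi=EQ^{+}(\mathbf 1_{\Omega},\mathbf 1_{\Omega}).
\]
Let $\bar p=(0,\ell,0)$. Its collisions with $q=(4E_{\infty},0,0)$ at $\la=\frac12$ produce two momenta with $p_{+}=2E_{\infty}$ and $p_{-}=\ell/2$. For small $\ell$ both lie in the open set $\Omega$, so $\Phi(\bar p)>0$. By Fatou's lemma, $\Phi\gtrsim1$ near $\bar p$. For the momenta in the statement, $E\approx r^{-2}$, and $\Theta_{r}p$ is close to $\bar p$ if $\delta_{2}$ is small and $r$ is large.
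\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2} (5)}]
The upper bounds are in (2) and (3). The set $w=-1$ is invariant, and $\dot r=-N$ on it. So there is $\delta_{3}>0$ such that every ray ending at $(t,r,E,w)$, with $r\leq R$ and $-1<w\leq-1+\delta_{3}$, reaches $r=R$ in bounded backward time and has $w\leq-\frac12$ there. By Lemma \ref{lem:far}, at all earlier times it has $w\leq-\frac12$, $-\dot r\approx1$, $b\lesssim1$ and $E(s)\approx E$.

For large $t$, this ray crosses the shell $|r-r_{\gamma}|\leq\delta$ during a time interval of length comparable to $1$, on which $r(s)\approx s\approx t$. On that interval
\[
r(s)^{2}E(s)(1-w(s))=\big(1+O(t^{-1})\big)\chi\,t^{2}E,
\]
where $\chi\approx1$ depends only on $(t,r,w)$. So Lemma \ref{lem:back} applies for all $E$ in an interval whose length and endpoints are comparable to $t^{-2}$. For these $E$, \eqref{lower} gives $f(t,r,E,w)\gtrsim t^{-2}$. Integrating, we obtain
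\[
n\gtrsim t^{-8},\qquad\rho\gtrsim\int(1-w)^{2}Ef\,dp\gtrsim t^{-10}\qquad(r\leq R).
\]
On the horizon, \eqref{dm} reads
\[
\frac{d}{dt}m(t,r_{H}(t))=4\pi r_{H}^{2}N\int\Big(U(1-w)^{2}+\Big(1-\frac{2m}{r_{H}}\Big)(1-w)\Big)Ef\,dp .
\]
The first term is comparable to $t^{-10}$, and the second is $O(t^{-19})$ by (2)--(4). Integration over $[t,\infty)$ gives $M_{+}-m(t,r_{H}(t))\approx t^{-9}$.
\end{proof}

\appendix
\section{The Einstein Equations in the Gauge \eqref{metric}}\label{app}
Let $\bar g$ be the metric on the $(t,r)$ plane and $\mathcal K$ its Gauss curvature. In the frame $e_{0},e_{1}$ the energy-momentum tensor has components $T_{00}=\rho$, $T_{01}=-j$, $T_{11}=P$. For a massless gas in spherical symmetry, the Einstein equations $\mathrm{Ric}=8\pi T$ take the standard form
\begin{equation}\label{einstein}
\nabla^{2}r=\frac{m}{r^{2}}\bar g-4\pi r\big(T-(P-\rho)\bar g\big),\qquad\mathcal K=\frac{2m}{r^{3}}-8\pi(\rho-P).
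\end{equation}
Define $\tilde a_{i}$ by $\nabla_{e_{i}}e_{0}=\tilde a_{i}e_{1}$. Then
\[
[e_{0},e_{1}]=\tilde a_{0}e_{0}-\tilde a_{1}e_{1},\qquad\tilde a_{0}=e_{1}\log N,\qquad\mathcal K=e_{0}\tilde a_{1}-e_{1}\tilde a_{0}+\tilde a_{1}^{2}-\tilde a_{0}^{2}.
\]
The null geodesic spray, divided by $E$, is \eqref{Xgeom} with $\tilde a_{i}$ in place of $a_{i}$. We contract the first equation of \eqref{einstein} with the independent vectors $e_{0}-e_{1}$ and $\nabla r=Ue_{0}+\Gamma e_{1}$. This shows that it is equivalent to $\tilde a_{0}=a_{0}$, $\tilde a_{1}=a_{1}$ and
\begin{equation}\label{e0m}
e_{1}m=m_{1}:=4\pi r^{2}(\Gamma\rho-Uj),\qquad e_{0}m=m_{0}:=4\pi r^{2}(UP-\Gamma j).
\end{equation}
So the Einstein--Boltzmann system implies \eqref{EB}. We need the converse.

\begin{lemma}
Every strong solution of \eqref{EB} satisfies $\tilde a_{i}=a_{i}$, \eqref{e0m}, and
\begin{gather}
e_{0}(r^{2}n)+e_{1}(r^{2}J)+r^{2}(a_{1}n+a_{0}J)=0,\label{number}\\
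e_{0}a_{1}-e_{1}a_{0}=a_{0}^{2}-a_{1}^{2}+\frac{2m}{r^{3}}-8\pi(\rho-P).\label{gauss}
\end{gather}
In particular, the connection coefficients in the frame are locally Lipschitz, and the full Einstein--Boltzmann system holds almost everywhere.
\end{lemma}
\begin{proof}
The functions $1$, $E$ and $Ew$ are collision invariants. Integrating the first equation of \eqref{EB} against them gives \eqref{number} and
\begin{equation}\label{conservation}
\begin{aligned}
e_{0}\rho+e_{1}j+2a_{0}j+a_{1}(\rho+P)+r^{-1}\big(2\Gamma j-U(3\rho-P)\big)&=0,\\
e_{0}j+e_{1}P+a_{0}(\rho+P)+2a_{1}j+r^{-1}\big(\Gamma(3P-\rho)-2Uj\big)&=0.
\end{aligned}
\end{equation}
By \eqref{EB}, $\tilde a_{0}=a_{0}$ and $e_{1}m=m_{1}$. Put $\Delta=e_{0}m-m_{0}$. Then
\[
r\,e_{0}U=m_{0}+\Delta+U^{2},\qquad r\,e_{1}U=m_{1}-U\Gamma .
\]
Applying $[e_{0},e_{1}]$ to $r$ gives $\tilde a_{1}=a_{1}+\Delta/(r\Gamma)$. From \eqref{conservation},
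\begin{align*}
e_{0}m_{1}-e_{1}m_{0}-a_{0}m_{0}+a_{1}m_{1}
&=4\pi r^{2}\big[a_{0}(U\rho-\Gamma j)+a_{1}(Uj-\Gamma P)\big]\\
&\quad-4\pi r\big[(\rho+j)(m_{0}+\Delta+U^{2})+(P+j)(m_{1}-U\Gamma)\big]\\
&=-4\pi r(\rho+j)\Delta .
\end{align*}
The last step uses only the definitions of $a_{i}$ and $m_{i}$. Applying $[e_{0},e_{1}]$ to $m$ now yields
\[
e_{1}\Delta=\Big(\frac{m_{1}}{r\Gamma}-a_{0}-4\pi r(\rho+j)\Big)\Delta .
\]
Since $\Delta=0$ for large $r$, it vanishes identically. This proves \eqref{e0m} and $\tilde a_{1}=a_{1}$.

In $e_{0}a_{1}-e_{1}a_{0}$, derivatives of moments occur only in the combination $-4\pi r[e_{0}(\rho+j)+e_{1}(j+P)]$. Substituting \eqref{e0m} and the sum of the two equations \eqref{conservation} gives \eqref{gauss}. This is the second equation of \eqref{einstein}.
\end{proof}

\end{document}
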